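\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{times,amsmath,amssymb,amsthm,cite}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\tO}{\widetilde O}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\In}{\operatorname{In}}
\newcommand{\eps}{\varepsilon}

\title{Data-Oblivious Shortest Paths\\ by Circuits of Near-Linear Size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that exact single-source shortest paths in an arbitrary directed
graph can be computed by a circuit whose size is within a polylogarithmic
factor of the length of the edge list. Like a sorting network, the circuit
is wired in advance. Both the graph and its weights are inputs.
For signed integer weights of $O(\log N)$ bits, where $N$ counts vertices and
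edges, it has $N\log^{O(1)}N$ Boolean gates. For arbitrary nonnegative real
lengths, it has $N\log^{O(1)}N$ gates that add, subtract, compare and select.
These circuits read random bits and report failure with small probability,
but they never give a wrong answer. For undirected graphs they are
deterministic. We also obtain near-linear circuits for strong components,
topological sorting and 2-SAT. All the Boolean results hold as time bounds on
multitape Turing machines.
As an application, if Alice has private facilities, Bob has private clients,
and each has part of a private road network, then one garbled circuit of
near-linear size finds the nearest facility to every client.
\end{abstract}

\section{Introduction}

Many location-based services measure distance along a network. The nearest
hospital is the one with the shortest driving time, which depends on one-way
streets, closures and traffic. The network may be as sensitive as the
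locations on it, as with the routes of a carrier or the lines of a utility.
This paper asks how much it costs to compute distances while hiding both.

\subsection{Secure Multi-party Computations}

General protocols for secure multi-party computation (SMC), starting with
Yao's~\cite{Yao}, evaluate a circuit at a cost proportional to its size.
Eppstein, Goodrich and Tamassia~\cite{EGT} observed that writing a geographic
computation as a circuit can inflate its cost considerably. They showed how to
avoid this for planar convex hulls, quadtrees and all nearest neighbors, by
algorithms whose memory accesses do not depend on the data.

\subsection{Data-Oblivious Algorithms}

The algorithms of~\cite{EGT} draw heavily on parallel algorithms, since a
large batch of memory accesses can be served by a sorting network. This method
does not reach Dijkstra's algorithm, or even breadth-first search. A search
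may need a long sequence of small steps, each determining what the next one
reads, and no exact algorithm with near-linear work and polylogarithmic depth
is known.

We use the strictest form of obliviousness, a fixed acyclic circuit of
constant-size black boxes. A \emph{Boolean circuit} has gates of fan-in two.
A \emph{real circuit} also has wires carrying real numbers, the constants $0$
and $1$, and gates that add, subtract or compare two reals, or select one of
them according to a bit. All our circuits are uniform.

The input graph is a list of $m$ edges on the vertices $1,\dots,n$, and
$N=n+m$. Let $\lambda\ge2$ be any integer that is at least $\log_2N$ and at
least the number of bits in any integer weight. The circuit depends only on
$n$, $m$ and $\lambda$. We write $\tO(x)$ for $(x+1)\lambda^{O(1)}$.
A \emph{zero-error} algorithm or circuit reads random bits and outputs either
a correct answer or \textsc{fail}. On every legal input it fails with
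probability at most $2^{-c\lambda}$, where $c$ is any constant chosen in
advance. The phrase ``with high probability'' refers to the same bound.

\subsection{Problems of Interest}

We consider the following problems.
\begin{itemize}
\item \emph{Shortest paths:} given a weighted digraph without negative cycles
and a source $s$, find the distance from $s$ to every vertex. This includes
reachability and breadth-first levels.
\item \emph{Strong components:} list the strong components of a digraph in
topological order.
\item \emph{Nearest facilities:} given a digraph with nonnegative lengths and
a set of sites, find the nearest site to every vertex. This is the network
analogue of the all nearest neighbors problem in~\cite{EGT}.
\end{itemize}

\subsection{Related Prior Work}

Blanton, Steele and Aliasgari~\cite{BSA} give quadratic data-oblivious
algorithms for breadth-first search and shortest paths, and Goodrich and
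Simons~\cite{GS} give oblivious external-memory algorithms for other graph
problems. There are near-linear \emph{protocols} for Dijkstra's
algorithm~\cite{KS,Ost}, based on oblivious RAM~\cite{GO} and related
techniques. They access memory at addresses computed during the run, so they
are not circuits. The usual conversion of the parallel algorithms
of~\cite{CF,RHMGZ} gives circuits of size $n^{3/2+o(1)}$ for sparse graphs.
Eppstein~\cite{Epp} shows that the most natural oblivious algorithms, fixed
sequences of edge relaxations, can require $\Omega(mn/\log n)$ steps even when
randomized. We know of no earlier circuits of size $\tO(N)$ even for directed
reachability.

Two recent results are close to ours. Dhulipala, Giliberti and Li~\cite{DGL}
solve undirected shortest paths with polynomial aspect ratio in external
memory, deterministically and within a polylogarithmic factor of the scanning
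bound. That model allows data-dependent block addresses. Haeupler, Jiang and
Saranurak~\cite{HJS} reduce directed distance problems to acyclic graphs of
almost-linear size, using an oracle for acyclic graphs to construct the
reduction itself. Our method follows the same outline, but we need a
construction that loses only polylogarithmic factors.

Several of our ingredients are known. Directed low-diameter decompositions,
and the use of sampling to classify vertices as light or heavy, are due to
Bernstein, Nanongkai and Wulff-Nilsen~\cite{BNW}. Ashvinkumar
{\it et al.}~\cite{ABC} build them from shortest-path calls. Assadi,
Hoppenworth and Wein~\cite{AHW} and Filtser~\cite{Fil} use nested
decompositions to approximate distances by acyclic graphs. The recursion on
distance intervals in Lemma~\ref{lem:settle} follows Cao, Fineman and
Russell~\cite{CFR} and Ghaffari and Trygub~\cite{GT}. Our treatment of negative
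weights adapts that of Fischer {\it et al.}~\cite{FHLRS}. We prove the versions
of these ingredients that we need.

\subsection{Our Results}

We give circuits of size $\tO(N)$ for the following tasks:
\begin{itemize}
\item directed shortest paths with signed integer weights, by zero-error
Boolean circuits that read only $\tO(1)$ random bits (Theorem~\ref{thm:neg});
\item directed shortest paths with nonnegative real lengths of unbounded
aspect ratio, by zero-error real circuits (Theorem~\ref{thm:real});
\item undirected shortest paths with nonnegative integer or real lengths, by
deterministic circuits (Theorems~\ref{thm:undir} and~\ref{thm:real});
\item strong components, topological sorting and 2-SAT, by zero-error Boolean
circuits (Theorem~\ref{thm:scc}).
\end{itemize}
These sizes are optimal up to polylogarithmic factors. The exponents of the
logarithms are large, and the circuits are deep. We have not tried to optimize
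either.

The main obstacle is a circularity. A good hierarchical decomposition of a
graph lets us compute distances without random access, but constructing the
decomposition requires distances in many subgraphs. We resolve this by showing
that a decomposition can improve itself (Lemma~\ref{lem:improve}). Any
decomposition, however poor, supports exact searches in a suitably lengthened
version of the graph. These searches produce a new decomposition whose
expected defect on each edge is half the old one, plus a small additive term.
Thus we may start from a trivial decomposition and iterate. A second new step
reduces real lengths to short integers at the cost of a polylogarithmic factor.

\section{Oblivious Shortest Paths}

In this section lengths are nonnegative integers. Throughout the paper, every
graph that arises has $2^{O(\lambda)}$ vertices and edges, and every integer
length has $O(\lambda)$ bits. We allow parallel edges and discard loops.
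We write $\|H\|$ for the number of vertices and edges of $H$, and $\|P\|$ for
the size of the subgraph $H[P]$ induced by a vertex set $P$.

\subsection{Background for Our Approach}

We describe our algorithms for a multitape Turing machine, and ``time'' always
means time on that machine. The following theorem then makes them oblivious.

\begin{theorem}[Pippenger and Fischer~\cite{PF}]\label{thm:PF}
A multitape Turing machine that runs for $t$ steps can be simulated by uniform
Boolean circuits of size $O(t\log t)$.
\end{theorem}

Random bits are part of the input. A randomized machine is stopped at its
stated time bound, and it outputs \textsc{fail} if it has not finished.

A machine can scan or merge-sort $x$ records of $\tO(1)$ bits in time $\tO(x)$.
By sorting, it can copy values from vertices to incident edges, take minima
over incoming edges, and form an induced subgraph, all in time $\tO(\|H\|)$.
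It implements recursion by keeping one frame per call on a stack tape. Each
call receives its own copy of the subgraph that it needs and never inspects
older frames. A call on a small subgraph is therefore cheap, however large the
whole input is. What the machine cannot do cheaply is fetch a few arbitrary
records from a large frame.

A \emph{labeled graph} $(H,\ell)$ has an initial label $\ell(v)$, possibly
$\infty$, at each vertex. Its \emph{distances} are
\[
 d(v)=\min_u\bigl(\ell(u)+\dist_H(u,v)\bigr),
\]
and a path attaining a finite minimum is \emph{optimal} for $v$. Our only
sequential tool is the following form of time-forward
processing~\cite{CGGTVV}.

\begin{lemma}[Sweeping]\label{lem:sweep}
Let $V_1,\dots,V_k$ be a given ordered partition of the vertices of $(H,\ell)$.
Suppose that every vertex at finite distance has an optimal path that never
moves to an earlier part. Then $d$ can be computed in time $\tO(\|H\|)$ plus
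one distance computation on each $H[V_i]$, with labels for which the answer is
$d$ restricted to $V_i$. In particular, an acyclic graph with a given
topological order takes time $\tO(\|H\|)$.
\end{lemma}
\begin{proof}
If $k>1$, recursively solve the first $\lfloor k/2\rfloor$ parts. For every
edge $(u,v)$ from these parts to the others, replace $\ell(v)$ by
$\min\{\ell(v),d(u)+w(u,v)\}$. Then recursively solve the remaining parts.
The assumed optimal paths to the first half stay in that half. Those to the
second half end with a portion inside the second half, whose first vertex now
has its exact distance as its label. No label is below the true distance, so
both subproblems inherit the hypothesis and have the required answers. Each
vertex and edge occurs in $O(\log k)$ frames.
\end{proof}

\subsection{Hierarchies and Tolls}

Let $H$ be strongly connected, with positive integer lengths $w$.
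A \emph{hierarchy} for $H$ is an ordered rooted tree $T$ of depth $O(\lambda)$
whose leaves are the vertices of $H$. Each internal node $x$ has a positive
integer \emph{width} $D(x)$ such that
\[
 \dist_H(u,v)\le D(x)\qquad\text{for all leaves $u,v$ below $x$.}
\]
An edge $(u,v)$ is \emph{backward} if $v$ precedes $u$ in the order of the
leaves, and \emph{forward} otherwise. The \emph{toll} $\tau_T(e)$ of a backward
edge is the width of the lowest common ancestor of its endpoints. A forward
edge has toll zero. The toll of a path is the sum of the tolls of its edges.

We name a node by the sequence of child indices that leads to it, so that
sorting names gives preorder. Each vertex carries its own name and the widths
of its ancestors. This takes $\tO(1)$ bits, so a hierarchy can accompany any
subset of the vertices.

\begin{lemma}\label{lem:estimate}
Given $H[P]$, labels $\ell$ on $P$, and the records of $T$ for $P$, we can
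compute in time $\tO(\|P\|)$ values $f(v)$, $v\in P$, such that
\begin{enumerate}
\item[(a)] $f(v)\ge\min_{u\in P}\bigl(\ell(u)+\dist_H(u,v)\bigr)$, and
\item[(b)] $f(v)\le\ell(u)+w(Q)+\tau_T(Q)$ for every path $Q$ from $u$ to $v$
in $H[P]$.
\end{enumerate}
\end{lemma}
\begin{proof}
Form a graph on the nodes of $T$ that have a leaf in $P$, including those
leaves. Label each node by the least label of a vertex of $P$ below it, and add
two kinds of arcs.
\begin{itemize}
\item From each internal node $x$, add an arc of length $D(x)$ to every vertex
of $P$ below $x$.
\item For each forward edge $(u,v)$ of $H[P]$, add arcs of length $w(u,v)$ from
$u$ to $v$ and from $u$ to every ancestor of $v$ that is not an ancestor
of~$u$.
\end{itemize}
There are $O(\lambda\|P\|)$ arcs, and all go forward in preorder. Let $f$ be
the distances of this labeled graph, computed by Lemma~\ref{lem:sweep}.

Let $g(v)$ be the right side of~(a). We claim that $f(x)$ is at least the
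minimum of $g$ over the vertices of $P$ below $x$. The initial labels satisfy
this. Arcs of the first kind preserve it by the definition of width, and arcs
of the second kind preserve it because $g(v)\le g(u)+w(u,v)$. This proves~(a).

For~(b), take the lowest common ancestors of the backward edges of $Q$, and let
$X$ consist of the highest of these nodes. Call the nodes of $X$, and the
leaves below no node of $X$, \emph{blocks}. The blocks divide the leaves into
intervals. Every backward edge of $Q$ stays within a block, so $Q$ visits
distinct blocks $x_1,\dots,x_t$ from left to right. Start at $x_1$, whose label
is at most $\ell(u)$. From $x_i$, go to the last vertex of $Q$ in that block,
paying $D(x_i)$ if $x_i\in X$ and nothing otherwise. The next edge of $Q$ gives
an arc of the same length to $x_{i+1}$. The widths paid are the tolls of
distinct edges of $Q$, which proves~(b).
\end{proof}

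\subsection{From Estimates to Exact Distances}

We now use rough estimates to decide which vertices a search will need soon.
Let $H$ have positive integer lengths, fix a set $S$ of sources, and put
$d(v)=\dist_H(S,v)$. A set $P$ with labels $\ell$ is \emph{ready} for the
interval $[a,a+L)$ if
\begin{enumerate}
\item[(R1)] $a\le d(v)\le\ell(v)$ for all $v\in P$;
\item[(R2)] $P$ contains every vertex with $a\le d(v)<a+L$;
\item[(R3)] each $v\in P$ has $\ell(v)=0$ if $v\in S$, and
$\ell(v)\le d(u)+w(u,v)$ for every edge $(u,v)$ of $H$ with $d(u)<a$.
\end{enumerate}
Readiness has the following consequence.
\begin{quote}
$(*)$ If $a\le d(v)<a+L$, then some $u\in P$ satisfies
$\ell(u)+\dist_H(u,v)=d(v)$ and $\dist_H(u,v)<L$, and every shortest path from
$u$ to $v$ lies in $P$.
\end{quote}
Indeed, let $u$ be the first vertex with $d(u)\ge a$ on a shortest path from
$S$ to $v$. Then $\ell(u)=d(u)$ by (R1) and (R3). Each vertex $z$ on a shortest
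path from $u$ to $v$ has $d(u)\le d(z)\le d(v)$, so it is in $P$ by (R2).

For an integer $\alpha\ge1$, an \emph{$\alpha$-filter} is a procedure that
takes a ready set $P$ and returns a subset of it in time $\tO(\|P\|)$. It must
keep every vertex with $d(v)<a+L$, and no vertex with $d(v)\ge a+\alpha L$. The
subset is again ready.

\begin{lemma}\label{lem:settle}
Given an $\alpha$-filter, we can compute $d$ exactly in time
$\tO(\alpha\|H\|)$.
\end{lemma}
\begin{proof}
The following procedure takes a set that is ready for $[a,a+L)$, where $L$ is
a power of two. It returns the vertices whose distances lie in this interval,
together with their distances.
\begin{enumerate}
\item Replace $P$ by the output of the filter. If it is empty, return.
\item If $L=1$, return the vertices with $\ell(v)=a$.
\item Recurse on a copy of $P$ for $[a,a+L/2)$, obtaining a set $F$.
\item For each edge $(u,v)$ of $H[P]$ with $u\in F$, replace $\ell(v)$ by
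$\min\{\ell(v),d(u)+w(u,v)\}$.
\item Recurse on $P\setminus F$ for $[a+L/2,a+L)$, and return both answers.
\end{enumerate}
Step~2 is correct by (R1) and $(*)$, since $\dist_H(u,v)<1$ forces $u=v$.
The call in Step~3 is clearly ready. The call in Step~5 is ready because $F$ is
exactly the set of vertices with distances in the first half, and Step~4
establishes (R3) for the edges leaving $F$. We start with all the vertices,
labels $0$ on $S$ and $\infty$ elsewhere, $a=0$, and $L=2^{O(\lambda)}$ larger
than every finite distance.

For a fixed $L$, the calls have distinct values of $a$, all multiples of $L$.
A vertex survives Step~1 only if $a\le d(v)<a+\alpha L$, which holds for at
most $\alpha$ of them. An edge survives only if its tail does. So the filtered
subgraphs for this $L$ have total size at most $\alpha\|H\|$. We charge the
work of each call other than the first to the nonempty filtered subgraph of its
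parent. There are $O(\lambda)$ values of $L$, and the bound follows.
\end{proof}

A list of $O(\lambda)$ hierarchies for $H$ is \emph{$\gamma$-good} if, for
every pair $u,v$, some shortest path $Q$ from $u$ to $v$ has toll at most
$\gamma\,w(Q)$ in some member of the list.

\begin{lemma}\label{lem:good}
Given a $\gamma$-good list, for an integer $\gamma\ge1$, we can compute exact
distances from or to any set of vertices in deterministic time
$\tO(\gamma\|H\|)$.
\end{lemma}
\begin{proof}
To filter a ready set, apply Lemma~\ref{lem:estimate} with each hierarchy, and
keep $v$ if one of its estimates is less than $a+(\gamma+1)L$. All estimates
are at least $d(v)$, by~(a) and (R1). If $d(v)<a+L$, then $(*)$ and~(b) give an
estimate of at most $d(v)+\gamma L$. So this is a $(\gamma+1)$-filter. For
distances to a set, reverse the edges and the order of each hierarchy.
\end{proof}

\subsection{Improving a Hierarchy}

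Let $G$ be strongly connected, with $n\ge2$ vertices and positive integer
lengths $w$. Let $D_0=2^{O(\lambda)}$ be a power of two that is at least $n$
times the largest length. Suppose we have an arbitrary hierarchy $T$ for $G$,
with widths at most $D_0$. For an integer $A=\tO(1)$ to be fixed below, we
lengthen each edge by a fraction of its toll:
\[
 w'(e)=w(e)+\lfloor\tau_T(e)/A\rfloor .
\]
Since $w(e)\ge1$, we have $\tau_T(e)\le A\,w'(e)$ for every edge. We would like
to search induced subgraphs with these lengths. However, lengthening edges and
deleting vertices can both invalidate the widths. We repair this by adding
edges that enforce them.

\begin{lemma}\label{lem:local}
For every nonempty vertex set $U$ there is a directed distance function
$\delta$ on $U$, with $\delta(v,v)=0$ and satisfying the triangle inequality,
such that
\begin{enumerate}
\item[(a)] $\delta(u,v)\ge\dist_G(u,v)$ for all $u,v\in U$;
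\item[(b)] $\delta(u,v)\le w'(e)$ for every edge $e=(u,v)$ of $G[U]$;
\item[(c)] given $G[U]$ and the records of $T$ for $U$, the $\delta$-distances
from or to any subset can be computed in deterministic time $\tO(\|U\|)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Restrict $T$ to $U$ and its ancestors. Give each internal node $x$ a new leaf
$h_x$ as its first child. Let $H$ be the graph on all leaves of this tree that
has the edges of $G[U]$, with lengths $w'$, and edges of length $D(x)$ in both
directions between $h_x$ and every other leaf below $x$, old or new. Then
$\|H\|=O(\lambda^2\|U\|)$. Let $\delta$ be $\dist_H$ restricted to $U$, so
that~(b) holds.

Map each $h_x$ to some vertex of $U$ below $x$, and map $U$ to itself. Every
edge of $H$ maps to a pair whose distance in $G$ is at most the length of that
edge. This proves~(a).

Any two leaves below $x$ are within distance $2D(x)$ in $H$. So the new tree,
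with its widths doubled, is a hierarchy for $H$. In it, an edge of $G[U]$ has
toll $2\tau_T(e)\le2A\,w'(e)$, and a new edge of length $D(x)$ has toll at most
$2D(x)$. This single hierarchy is therefore $2A$-good, and
Lemma~\ref{lem:good} gives~(c).
\end{proof}

Let $h=O(\lambda)$ be a power of two with $h\ge\log_2n+2$.

\begin{lemma}\label{lem:split}
Let $|U|\ge2$, and let $D\le D_0$ be a power of two. In time $\tO(\|U\|)$, using
$\tO(1)$ random bits, we can either give up or find an ordered partition of $U$
into at most three parts, with the following guarantees.
\begin{enumerate}
\item[(a)] Each part has at most $\frac34|U|$ vertices or is marked
\emph{narrow}. In a narrow part, all distances in $G$ are at most $D/2$.
\item[(b)] For each edge $e$ of $G[U]$, the probability of returning a
partition in which $e$ goes to an earlier part is at most $32h\,w'(e)/D$.
\item[(c)] We give up with probability at most $1/D_0$.
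\end{enumerate}
\end{lemma}
\begin{proof}
Using Lemma~\ref{lem:local}, write $\Out(S,r)=\{v\in U:\delta(S,v)\le r\}$ and
$\In(S,r)=\{v\in U:\delta(v,S)\le r\}$. Put $R=D/16$ and $g=R/h$.
A \emph{random radius above $r$} is $\rho=r+j$, with $j$ uniform in
$\{0,\dots,g-1\}$, if $g\ge1$. It is $\rho=r$ if $g<1$. For fixed $S$ and $r$,
an edge $e$ leaves $\Out(S,\rho)$ with probability at most $w'(e)/g$. For
$g\ge1$ this follows from Lemma~\ref{lem:local}(b), and for $g<1$ the bound
exceeds one. The same bound holds for entering $\In(S,\rho)$. We proceed as
follows.
\begin{enumerate}
\item Draw $k=O(\lambda)$ independent samples $z_i\in U$, each within total
variation distance $1/16$ of uniform. Call $v$ \emph{out-light} if
$\delta(v,z_i)\le R$ for at most $5k/8$ of the samples, and \emph{in-light} if
$\delta(z_i,v)\le R$ for at most $5k/8$ of them.
\item If at least $|U|/4$ vertices are out-light, let $S$ be the set of these
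vertices and let $r=0$. While $|\Out(S,r+g)|>\frac34|U|$, do the following.
Give up if $|S|=1$. Otherwise, split $S$ as evenly as possible, replace it by
the half $S'$ with the larger $|\Out(S',r+g)|$, and increase $r$ by $g$.
When the loop ends, take a random radius $\rho$ above $r$ and return
$\bigl(U\setminus\Out(S,\rho),\ \Out(S,\rho)\bigr)$.
\item Otherwise, if at least $|U|/4$ vertices are in-light, act symmetrically
and return $\bigl(\In(S,\rho),\ U\setminus\In(S,\rho)\bigr)$.
\item Otherwise, choose a vertex $z$ that is neither out-light nor in-light,
and a random radius $\rho$ above $2R$. Let $Y=\Out(z,\rho)$ and
$Z=\In(z,\rho)$. Give up if $|Y\cap Z|\le|U|/2$. If not, return
$(U\setminus Y,\ Y\cap Z,\ Y\setminus Z)$ and mark the middle part narrow.
\end{enumerate}
This takes $O(\lambda)$ searches.

The loop in Step~2 maintains $|\Out(S,r)|\ge|U|/4$, since the better half
covers more than $\frac38|U|$ vertices. On exit, $\Out(S,\rho)$ thus has
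between $\frac14|U|$ and $\frac34|U|$ vertices. Step~3 is symmetric. In Step~4
the outer parts have fewer than $|U|/2$ vertices. Any two vertices of the
middle part are at $\delta$-distance at most $2\rho\le6R<D/2$, through $z$.
With Lemma~\ref{lem:local}(a), this proves~(a).

An edge that goes to an earlier part must leave the chosen out-ball or enter
the chosen in-ball. Conditioned on the samples, this has probability at most
$2w'(e)/g=32h\,w'(e)/D$, which proves~(b).

Call the samples \emph{accurate} if $|\Out(v,R)|\le\frac34|U|$ for every
out-light $v$, $|\Out(v,R)|>\frac12|U|$ for every other $v$, and the same holds
for in-balls. By Hoeffding's inequality this fails with probability at most
$2ne^{-k/128}$, which is at most $1/D_0$ for a suitable $k$. Suppose the
samples are accurate. Step~2 halves $S$ at most $h-1$ times, so $r+g\le R$
throughout, and a single out-light vertex cannot pass the loop test. Hence
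Step~2 does not give up, and neither does Step~3. In Step~4, more than half of
the vertices are neither out-light nor in-light. For each such $v$, the sets
$\Out(z,R)$ and $\In(v,R)$ intersect, as do $\Out(v,R)$ and $\In(z,R)$. So
$v\in Y\cap Z$, and Step~4 does not give up. This proves~(c).
\end{proof}

Now fix
\[
 \Delta=\lceil\log_{4/3}n\rceil+\log_2D_0+1,\qquad
 \beta=(32h+1)\Delta=O(\lambda^2),\qquad A=2\beta .
\]

\begin{lemma}[Self-improvement]\label{lem:improve}
From any hierarchy $T$ for $G$ with widths at most $D_0$, we can construct
another such hierarchy $T'$ in time $\tO(\|G\|)$, using $\tO(1)$ random bits,
so that every edge satisfies
\[
 \mathbf E[\tau_{T'}(e)]\le\beta\,w(e)+\tfrac12\tau_T(e).
\]
\end{lemma}
\begin{proof}
We build $T'$ from the top, starting with all the vertices and $D=D_0$. A call
$(U,D)$ maintains that all $G$-distances within $U$ are at most $D$. If
$|U|=1$, it makes a leaf. Otherwise $D\ge1$, and it makes a node of width $D$
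and applies Lemma~\ref{lem:split}. If that gives up, the children are the
individual vertices of $U$. If not, we recurse on the nonempty parts in order,
with $D/2$ for a narrow part and $D$ for the others. The widths are valid for
every outcome of the random choices.

Each step down shrinks $|U|$ by a factor of $3/4$ or halves $D$, so the depth
is at most $\Delta$. The sets at one depth are disjoint, which gives the time
bound. All calls at one depth use the same random bits, and different depths
use independent bits.

Fix an edge $e$ and a depth, and condition on the earlier depths. At most one
node at this depth contains both endpoints of $e$. If its width is $D$, it
gives $e$ a toll of $D$ with probability at most $32h\,w'(e)/D+1/D_0$. Its
expected contribution is thus at most $(32h+1)w'(e)$. Summing over depths gives
\[
 \mathbf E[\tau_{T'}(e)]\le\beta\,w'(e)\le\beta\,w(e)+\beta\,\tau_T(e)/A .
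 \qedhere
\]
\end{proof}

The running time in Lemma~\ref{lem:improve} does not depend on the quality of
$T$, and $T$ is discarded afterwards. Repeated applications therefore have
additive cost.

\begin{lemma}\label{lem:hier}
In time $\tO(\|G\|)$, using $\tO(1)$ random bits, we can construct a hierarchy
$T$ for $G$ with $\mathbf E[\tau_T(e)]\le3\beta\,w(e)$ for every edge. Its
widths are powers of two that do not increase downwards, and its root has
width $D_0$.
\end{lemma}
\begin{proof}
Start with a root of width $D_0$ whose children are all the vertices. After $t$
applications of Lemma~\ref{lem:improve}, induction shows that the expected toll
of $e$ is at most $2\beta\,w(e)+D_0/2^t$. Take $t=\log_2D_0$.
\end{proof}

\subsection{Our Oblivious Shortest Path Method}

Consider a labeled digraph with nonnegative integer lengths. Its labels are
integers or $\infty$, and we may assume that the least label $\ell_{\min}$ is
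finite. We compute its distances as follows.
\begin{enumerate}
\item Add a source $s$, with an edge of length $\ell(v)-\ell_{\min}$ to each
vertex $v$ of finite label. If there are now $\nu$ vertices, replace each
length $y$ by $\nu y+1$.
\item Add edges in both directions between $s$ and every other vertex, of a
length $M$ that exceeds the length of every simple path so far. Call the
result $G$.
\item Construct $k=O(\lambda)$ independent hierarchies for $G$ by
Lemma~\ref{lem:hier}. Run Lemma~\ref{lem:good} with $\gamma=6\beta$ to obtain
distances $d$ from $s$.
\item Fail unless $d(s)=0$ and every other vertex has a finite value with
$d(v)=\min_{(u,v)}\bigl(d(u)+w(u,v)\bigr)$.
\item Output $\infty$ for $v$ if $d(v)\ge M$, and
$\ell_{\min}+\lfloor d(v)/\nu\rfloor$ otherwise.
\end{enumerate}

Fix one shortest path for each pair of vertices of $G$. By Markov's inequality,
its toll in each hierarchy is at most $6\beta$ times its length with
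probability at least $1/2$. The list is therefore $6\beta$-good except with
probability $\nu^22^{-k}$, and in that case Step~3 is correct and finishes in
time.

The test in Step~4 accepts only the true distances. It implies that $d(v)$ is
at most the length of every path from $s$ to $v$. Conversely, following edges
that attain the minimum backwards from $v$ strictly decreases $d$, so it leads
to $s$ along a path of length $d(v)$. Step~5 is correct because a simple path
has fewer than $\nu$ edges. This establishes our basic result.

\begin{theorem}\label{thm:nonneg}
The distances of a labeled digraph with nonnegative integer lengths can be
computed in zero-error time $\tO(N)$, and hence by zero-error Boolean circuits
of size $\tO(N)$, using $\tO(1)$ random bits.
\end{theorem}

\section{Some Combinatorial Problems}

We next treat strong components, negative weights and undirected graphs. The
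first and last are also needed for real lengths.

\subsection{Strong Components}

\begin{theorem}\label{thm:scc}
The strong components of a digraph can be listed in topological order in
zero-error time $\tO(N)$, and by zero-error Boolean circuits of size $\tO(N)$.
The same bounds hold for solving a 2-SAT formula of size $N$.
\end{theorem}
\begin{proof}
Give each edge length $1$. Add edges of length $M=2^{c'\lambda}$ in both
directions between one vertex and all the others, and apply
Lemma~\ref{lem:hier}. Fail if some original edge has toll at least $M$. This
has probability at most $3\beta m/M$, which is as small as required for a large
enough constant $c'$.

Otherwise, regard leaves as having width zero, and take the highest nodes of
width less than $M$. They partition the vertices into intervals. Vertices in
one interval are at distance less than $M$, so they reach each other by
original edges. An original edge between different intervals is forward, since
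it would otherwise have toll at least $M$. So the intervals are the strong
components in topological order.

For 2-SAT, apply this to the implication graph. The formula is satisfiable
exactly when no variable shares a component with its negation. In that case,
making the later literal of each variable true satisfies it~\cite{APT}.
\end{proof}

\subsection{Negative Weights}

A potential $\phi$ changes the weight $c(u,v)$ of an edge to the \emph{reduced
weight} $c(u,v)+\phi(u)-\phi(v)$. This preserves shortest paths and the weights
of cycles. The following scaling step is the bottom-up method of Fischer
{\it et al.}~\cite{FHLRS}, expressed with our hierarchies.

\begin{lemma}\label{lem:scale}
Let $G$ be strongly connected, with no negative cycle and with integer weights
$c(e)\ge-2B$, where $B\ge1$ is an integer. In time $\tO(\|G\|)$, using $\tO(1)$
random bits, we can find with high probability an integer potential with values
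in $[-nB,0]$ that makes all reduced weights at least $-B$.
\end{lemma}
\begin{proof}
Put $c'(e)=c(e)+B$ and $w(e)=c(e)+3B\ge1$. Construct independent hierarchies
$T_1,\dots,T_k$ for the lengths $w$, with $k=O(\lambda)$. The
\emph{$j$-clusters} of $T_i$ are the leaf sets of its highest nodes of width at
most $2^j$, where leaves have width zero. Let $\phi_{i,j}(v)\in[-nB,0]$ be the
least $c'$-weight of a possibly empty path that ends at $v$ and lies in the
$j$-cluster of $v$ in $T_i$. For $j=-1$ these values are zero. For
$j=\log_2D_0$ there is only one cluster, so $\phi_{1,j}$ makes all reduced
$c'$-weights nonnegative. It is the potential we want.

We compute level $j$ from level $j-1$. Fix $i$ and $i'\ne i$. Let $p(v)$ be the
position, from the left, of the $(j-1)$-cluster of $v$ in $T_{i'}$, and put
\[
 \psi(v)=\phi_{i',j-1}(v)-(n+1)B\,p(v).
\]
Under $\psi$, an edge $(u,v)$ with $p(u)=p(v)$ has nonnegative reduced
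$c'$-weight. An edge with $p(u)<p(v)$ has reduced $c'$-weight at least
$-B-nB+(n+1)B=0$. Call the remaining edges \emph{bad}. Each bad edge has toll at
least $2^j$ in $T_{i'}$.

Keep only the edges inside $j$-clusters of $T_i$, start with all labels zero,
and repeat the following $12\beta+1$ times. First replace the labels by the
$c'$-distances over the edges that are not bad. To do so, apply
Theorem~\ref{thm:nonneg} to the reduced weights with labels $\ell-\psi$, and
add $\psi$ to the result. Then relax every bad edge once. The final label of
$v$ is at least $\phi_{i,j}(v)$, with equality if some path attaining
$\phi_{i,j}(v)$ has at most $12\beta$ bad edges. We take the minimum of the
final labels over all $i'\ne i$.

Condition on $T_i$, and fix a simple path $Q$ attaining $\phi_{i,j}(v)$, with
$|Q|$ edges. Since $c'(Q)\le0$, we have $c(Q)\le-B|Q|$. Its endpoints share a
$j$-cluster, so $G$ has a return path of $w$-length, and hence $c$-weight, at
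most $2^j$. There are no negative cycles, so $B|Q|\le2^j$. Therefore
\[
 w(Q)=c'(Q)+2B|Q|\le2^{j+1}.
\]
The expected number of bad edges of $Q$ for each $i'$ is thus at most
$3\beta\cdot2^{j+1}/2^j=6\beta$. Each $i'$ independently succeeds for $v$ with
probability at least $1/2$. A union bound over $i$, $j$ and $v$ completes the
proof. In all we make $\tO(1)$ calls to Theorem~\ref{thm:nonneg}.
\end{proof}

\begin{theorem}\label{thm:neg}
Single-source distances in a digraph with signed integer weights and no
negative cycle can be computed in zero-error time $\tO(N)$, and by zero-error
Boolean circuits of size $\tO(N)$, using $\tO(1)$ random bits. If the graph has
a negative cycle, the output is always \textup{\textsc{fail}}.
\end{theorem}
\begin{proof}
Fail if the input has a negative loop. Let $W=2^\lambda$, and add edges of
weight $2nW$ in both directions between the source $s$ and every other vertex.
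A simple path or cycle that uses a new edge has weight greater than $nW$. So we
create no negative cycle and change no finite distance, and the unreachable
vertices are those whose new distance exceeds $nW$.

Multiply all weights by $2n$. Apply Lemma~\ref{lem:scale} for decreasing powers
of two $B$, starting at one that is at least $nW$ and ending at $1$, and
reweight each time. Let $\Phi$ be the sum of the potentials. Fail unless all
weights reduced by $\Phi$ are at least $-1$. A negative simple cycle now has
weight at most $-2n$ and at most $n$ edges, so it cannot pass this test.

Add $2$ to every reduced weight and compute distances $\hat d$ from $s$ by
Theorem~\ref{thm:nonneg}. A simple path from $s$ to $v$, of weight $y$ before
scaling and with $t<n$ edges, now has length $2ny+2t+\Phi(s)-\Phi(v)$. The
required distance is therefore
$\lfloor(\hat d(v)-\Phi(s)+\Phi(v))/(2n)\rfloor$.
\end{proof}

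\subsection{Undirected Graphs}

Rozho\v n {\it et al.}~\cite[Theorem~1.1]{RGHZL} give a deterministic PRAM
algorithm that finds a $(1+\eps)$-approximate shortest path tree in an
undirected graph with nonnegative weights. For constant $\eps$ it takes
polylogarithmic time and near-linear work. We use it with $\eps=1$ and
polynomially bounded weights. Any PRAM algorithm with these bounds runs in
near-linear time on tapes: to simulate a step, sort its memory requests
together with the list of cells used so far.

\begin{theorem}\label{thm:undir}
The distances of a labeled undirected graph with nonnegative integer lengths
can be computed in deterministic time $\tO(N)$, and by deterministic Boolean
circuits of size $\tO(N)$.
\end{theorem}
\begin{proof}
Reduce to one source and positive lengths as in Step~1 of the method of
Theorem~\ref{thm:nonneg}, using undirected edges. By Lemma~\ref{lem:settle} it
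suffices to give a $4$-filter.

Let $P$ be ready for $[a,a+L)$, and let $p=|P|$. Add to $H[P]$ a root joined to
each $v$ by an edge of length $\ell(v)-a$. Replace each length $y$, possibly
infinite, by $\min\{4p,\lfloor yp/L\rfloor+1\}$. Compute a $2$-approximate
shortest path tree from the root, and find its root distances by pointer
jumping. Keep the vertices whose tree distance is less than $4p$.

If $d(v)<a+L$, then $(*)$ gives a path from the root to $v$ with at most $p$
edges and unrounded length less than $L$. Its rounded length is less than $2p$,
so $v$ is kept. Conversely, the tree path to a kept vertex has no edge of
rounded length $4p$, so its unrounded length is less than $4L$. By (R1),
$d(v)<a+4L$.
\end{proof}

\section{Real Lengths}

Geographic lengths are naturally real numbers, and the geometric black boxes
of~\cite{EGT} treat coordinates as single values. In this section we allow
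arbitrary nonnegative real lengths, and we may take $\lambda=\Theta(\log N)$.
A tape cell may now hold a real, and the machine has a constant number of
registers for adding, subtracting and comparing reals. The simulation in
Theorem~\ref{thm:PF} moves the contents of cells as indivisible items, so it
turns such a machine into a real circuit. Sorting and Lemma~\ref{lem:sweep} are
unchanged.

Lemma~\ref{lem:settle} pays for every distance scale, and there may now be very
many scales. We instead divide the edges at the median scale at which their
endpoints become strongly connected. This resembles Tarjan's method for
hierarchical clustering by strong components~\cite{Tar}. We also use a simple
grouping rule.

\begin{lemma}\label{lem:group}
In a labeled graph with at most $p$ vertices, suppose that
$f(v)\le d(v)\le f(v)+\eta$ for all $v$. Sort the vertices by $f$, and cut the
list wherever consecutive values differ by more than $\eta$. Then no optimal
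path moves to an earlier group. The distances in a group lie in $[a,a+p\eta]$,
where $a$ is its least value of $f$.
\end{lemma}
\begin{proof}
If $u$ is in an earlier group than $v$, then $d(u)\le f(u)+\eta<f(v)\le d(v)$,
whereas $d$ does not decrease along an optimal path. The values of $f$ within a
group span at most $(p-1)\eta$.
\end{proof}

Let $(H,\ell)$ be strongly connected, with finite labels, $p$ vertices and
$\mu$ edges. If $p=1$ we return the label. Otherwise $p\le\mu$, and we use the
following procedure, in which $H_{\le\theta}$ is the spanning subgraph of the
edges of length at most $\theta$.
\begin{enumerate}
\item Find the least edge length $\theta$ such that at least $\mu/2$ edges of
$H$ have both endpoints in one strong component of $H_{\le\theta}$. Use binary
search on the sorted lengths and Theorem~\ref{thm:scc}.
\item In $H$, contract each strong component of $H_{\le\theta}$, give it the
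least label of its vertices, and discard loops. Solve this graph recursively.
Let $\pi(v)$ be the distance found for the component of $v$. If $\theta=0$,
return $\pi$.
\item Form \emph{coarse groups} by Lemma~\ref{lem:group}, with $f=\pi$ and
$\eta=p\theta$. Sweep these groups by Lemma~\ref{lem:sweep}, solving each by
Steps~4 and~5.
\item For a coarse group $X$, let $a$ be its least value of $\pi$, and put
$\eps=\theta/(2p^2)$. Subtract $a$ from its current labels. In a copy of
$H[X]$, replace every label and length $y$ by the integer
$\lfloor\min\{y,p^2\theta\}/\eps\rfloor$. Compute the distances $\hat d$ of the
copy by Theorem~\ref{thm:nonneg}, and then restore the labels of $X$.
\item Divide $X$ into \emph{fine groups} by Lemma~\ref{lem:group}, with
$f=a+\eps\hat d$ and $\eta=p\eps$. Sweep these groups, solving each by Step~6.
\item In a fine group, delete all edges of length at least $\theta$. Find the
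strong components of what remains in topological order, and sweep them, solving
each recursively with its real lengths and labels.
\end{enumerate}

\begin{theorem}\label{thm:real}
Single-source distances in a digraph with nonnegative real lengths can be
computed by zero-error real circuits of size $N\log^{O(1)}N$. For undirected
graphs the circuits can be made deterministic.
\end{theorem}
\begin{proof}
Label the source $0$, and label every other vertex by one plus the sum of all
lengths. A vertex keeps the latter value exactly when it is unreachable. Sweep
the strong components in topological order, and apply the procedure to each.

We first check correctness. Contraction does not increase distances.
Conversely, a simple optimal path in the contracted graph expands to a path in
$H$ by inserting fewer than $p$ edges, each of length at most $\theta$. Hence
$\pi\le d\le\pi+p\theta$, which justifies Steps~2 and~3.

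In a coarse group we have $0\le d-a\le p^2\theta$. The shifted labels are thus
nonnegative. Capping labels and lengths at $p^2\theta$ changes no distance,
because any path that uses a capped value costs at least $p^2\theta$. Rounding
down loses at most $\eps$ on the label and on each edge of a simple path. So
$a+\eps\hat d\le d\le a+\eps\hat d+p\eps$, which justifies Step~5. Distances
within a fine group differ by at most $p^2\eps=\theta/2$. No optimal path uses
an edge of length at least $\theta$ inside such a group, which justifies
Step~6.

The integers in Step~4 are at most $2p^4$. Each is obtained by multiplying a
real by $2p^2$ and dividing by $\theta$, which takes $O(\lambda)$ additions,
subtractions and comparisons by binary multiplication and long division.
Step~5 needs only the integers $\hat d$.

The recursive call in Step~2 has at most $\mu/2$ edges. The calls in Step~6 are
on disjoint sets, and each of their edges has endpoints that are strongly
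connected by edges shorter than $\theta$. By the minimality of $\theta$, they
have fewer than $\mu/2$ edges in total. So the recursion has depth
$O(\log\mu)$, and the instances at each depth have at most $\mu$ edges in
total. Apart from recursion, a call takes time $\tO(\mu)$, including the
handling of single vertices. The total time is therefore $\tO(N)$. Each
randomized subroutine uses fresh bits and is either correct or reports failure,
so a union bound gives the zero-error guarantee.

For an undirected graph, view each edge as two arcs. Every graph in the
procedure is then symmetric. We use Theorem~\ref{thm:undir} in Step~4. Strong
components are now connected components, which may be listed in any order. We
find them by simulating a deterministic parallel connectivity
algorithm~\cite{SV}.
\end{proof}

\section{Nearest Facilities}

Let $s_0,\dots,s_{t-1}$ be distinct sites in a digraph with nonnegative integer
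lengths. Reverse the edges and multiply their lengths by $n$. Label $s_i$ by
$i$, and label the other vertices $\infty$. If Theorem~\ref{thm:nonneg} returns
a finite value $d(v)$, then $\lfloor d(v)/n\rfloor$ is the distance from $v$ to
its nearest site, and $d(v)\bmod n$ is the least index of such a site. One more
sort delivers these answers to a given list of clients.

The answers are a deterministic function of the input, and the circuit computes
them except with probability $2^{-\lambda}$. The parties can supply its random
bits as the exclusive-or of their own, and evaluate it with Yao's
protocol~\cite{Yao}.

\begin{corollary}
Suppose that Alice and Bob each hold private lists of weighted edges, sites and
clients, of public lengths, and that $N$ bounds the total size. Assuming
oblivious transfer, there is a constant-round protocol that gives each party
the nearest site to each of its clients in the combined network, and the
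distance to that site. It is secure against semi-honest parties, up to an
additional statistical error of $O(2^{-\lambda})$. Its communication and
computation are $\tO(N)$ times a polynomial in the security parameter.
\end{corollary}

\section{Conclusion}

Shortest paths can be computed with a memory access pattern fixed in advance,
at polylogarithmic overhead, although no comparably efficient algorithm of
polylogarithmic depth is known. Several questions remain.
\begin{itemize}
\item Are there deterministic near-linear circuits for directed reachability?
Our directed circuits use randomness to find balanced cuts and to choose their
radii.
\item How small can the power of the logarithm be made? In particular, can
breadth-first levels be computed with $O(N\log N)$ operations on words, matching
the geometric bounds of~\cite{EGT}?
\item Can circuits of size $\tO(N)$ for shortest paths have depth
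$N^{1-\Omega(1)}$?
\item Do exact Euclidean shortest paths among polygonal obstacles have
near-linear circuits with constant-size geometric gates?
\end{itemize}

\end{document}
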